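\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Distortion growth functions of hyperbolic groups]{On the quantitative quasi-isometry problem for hyperbolic groups: which functions are distortion growth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the best constants $(\lambda,c)$ of a quasi-isometric embedding of an $R$-ball of one hyperbolic group into another can grow with $R$. Up to $R^{1/3}$, the growth rates of $\lambda+c$ are exactly the non-decreasing functions whose upper bounds can be certified in exponential time. For large fixed $\lambda$, the same condition describes all growth rates of $c$. In particular, logarithmic growth, a dense set of exponents in $[0,1/3]$ and arbitrarily slow computable growth all occur between hyperbolic groups.
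\end{abstract}

\keywords{Quasi-isometric embeddings, hyperbolic groups, distortion growth, quantitative quasi-isometry problem, tilings}
\subjclass[2020]{20F67, 20F65, 51F30}

\maketitle

\section{Introduction}

The quantitative quasi-isometry problem, studied by Shchur \cite{Sh}, asks how badly one space fails to embed quasi-isometrically in another. One embeds the ball of radius $R$ with constants $(\lambda,c)$ and lets $R$ grow. The infimum $D(R)$ of $\lambda+c$ is the \emph{distortion growth}. One may also fix $\lambda$ and consider the infimum $c_\lambda(R)$ of the additive constant, as in Cornulier's theory of sublinear bilipschitz maps \cite{Co2}. In this article we find out which functions arise in this way when both spaces are hyperbolic groups.

\subsection{First examples}

Both functions are at most linear, and $D$ is bounded exactly when a quasi-isometric embedding exists. Shchur proves that $D$ is linear from $\HH^3$ to a regular tree and at least of order $\sqrt R$ from $\HH^2$ to a tree, and he discusses $\sqrt R$ as a natural order for hyperbolic spaces. He also finds two non-quasi-isometric negatively curved manifolds with $D(R)\lesssim\log R$. There the logarithm comes from a Jordan block. Logarithmic errors of the same origin occur between Lie groups \cite{Co1,Pa}, and errors given by powers of $R$ occur between nilpotent groups \cite{Co2,LPT}.

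These last mechanisms do not produce pairs of hyperbolic groups. To our knowledge, no pair of hyperbolic groups was known for which $D$ is unbounded and $o(\sqrt R)$. One could expect that a cocompact discrete group leaves room for only a few types of growth.

\subsection{Main result}

There is one obvious restriction. A ball of radius $R$ has exponentially many points, so an inequality $D(R)\le k$ has a certificate which can be checked in time $2^{O(R)}$. We call a non-decreasing, at most linear function with this property \emph{admissible} (Definition \ref{admissible}). We write $\psi\preceq\psi'$ if $\psi(R)\le C\psi'(CR)+C$ for some $C$, and we say that $\psi,\psi'$ are equivalent, $\psi\simeq\psi'$, if this holds in both directions. Our main result says that below $R^{1/3}$ there is no other restriction.

\begin{theorem}\label{mainD}
Let $\psi\preceq R^{1/3}$ be a non-decreasing function. There is a pair of hyperbolic groups with $D\simeq\psi$ if and only if $\psi$ is equivalent to an admissible function.
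\end{theorem}

For the additive constant the description covers the whole range.

\begin{theorem}\label{mainc}
Let $\psi$ be a non-decreasing function. There is a pair of hyperbolic groups with $c_\lambda\simeq\psi$ for all sufficiently large $\lambda$ if and only if $\psi$ is equivalent to an admissible function.
\end{theorem}

The existence statements follow from Theorem \ref{precise}, whose groups are torsion-free and of cohomological dimension $3$. Thus $\log R$, $\log\log R$ and $R^\alpha$, for every rational $0<\alpha\le1/3$, are exact orders of distortion growth between hyperbolic groups. There is no gap above bounded distortion. A hyperbolic group can embed in another with a logarithmic error without embedding quasi-isometrically. Finally, quasi-isometric embeddability of hyperbolic groups is a $\Sigma^0_2$-complete problem. These consequences are collected in Section \ref{examples}. We do not determine the possible orders of $D$ between $R^{1/3}$ and $R$.

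The form of the answer recalls the work of Sapir, Birget and Rips on Dehn functions \cite{SBR}. For the different question of subgroup distortion in hyperbolic groups, see \cite{DR}.

\subsection{Proof}

We glue copies of $\HH^3$ along geodesics, following a pattern which is invariant under a hyperbolic group $\Gamma$. An embedding of a large ball must send copies to copies and respect the pattern. This lets us impose arbitrary local rules on the embedding. Our rules make it carry the computation of a Turing machine, and the machine dictates the speed at which a certain line is mapped along its image. To the same line we attach a second group, which can only be mapped at constant speed. The two parametrizations drift apart by a prescribed amount $\Delta(R)$. We show that absorbing this drift requires $\lambda(\lambda+c)\gtrsim\Delta(R)$, and that this bound is attained.

Several ingredients are classical. We use the Rips construction \cite{Ri}, the simulation of machines by Wang tiles \cite{Ro}, and rigid graphs as labels \cite{HN}. Pulling local rules back along a quotient with finitely generated kernel, and using non-amenability to start computations, are ideas from symbolic dynamics \cite{ABJ,BSS}. The copies of $\HH^3$ are located by coarse topology in the manner of \cite{KK}, sharpened by a separation argument in the manner of \cite{BST,Sh}. Comparing two speeds along a cyclic edge group underlies the stretch factors of Cashen and Martin \cite{CM}. Here the average speeds may agree, and the obstruction lies in the fluctuation.

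\section{Basic definitions}

Groups carry word metrics, and $B(R)$ is the ball of radius $R$ about the identity. The letter $C$ denotes positive integer constants which may change from line to line. They depend on the groups, but never on $R$, $\lambda$ or $c$.

\begin{definition}
Let $\lambda\ge1$ and $c\ge0$. A map $f$ is a \emph{$(\lambda,c)$-embedding} if for all $x,y$
$$\frac1\lambda\bigl(d(x,y)-c\bigr)\le d(f(x),f(y))\le\lambda\,d(x,y)+c.$$
For groups $G,G'$, we let $D(R)$ be the infimum of $\lambda+c$ over all $(\lambda,c)$-embeddings of $B(R)\subset G$ into $G'$, and $c_\lambda(R)$ the infimum of $c$ for a given $\lambda$.
\end{definition}

\begin{definition}\label{admissible}
A non-decreasing function $\Delta$ from positive integers to positive integers is \emph{admissible} if $\Delta(R)\le R$ and there is a non-deterministic Turing machine with the following property. On input $(R,k)$ with $k\le R$, all its runs stop within $2^{CR}$ steps, and some run accepts if and only if $k\ge\Delta(R)$.
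\end{definition}

\section{General discussion}

\subsection{The restriction coming from complexity}

\begin{proposition}\label{necessary}
For any two hyperbolic groups, $D$ and $c_\lambda$ (for integer $\lambda$) are equivalent to admissible functions.
\end{proposition}

\begin{proof}
Let $k(R)$ be the least integer $k\ge1$ such that $B(R)$ has a $(k,k)$-embedding. Then $k(R)\le2R$, so $D\simeq\min\{R,k(R)\}$. To certify $k(R)\le k$, guess a word of length at most $kR+k$ for each point of $B(R)$ and check all pairs. Distances in a hyperbolic group are computable in polynomial time \cite{E}, so this takes $2^{CR}$ steps. For $c_\lambda$, use $(\lambda,k)$-embeddings.
\end{proof}

\subsection{Hyperbolic groups}

We use freely the basic geometry of quasiconvex sets and of nearest point projections, and the fact that undistorted subgroups are quasiconvex \cite{BH}. We also need three standard results.

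\begin{itemize}
\item[(H1)] Fix quasiconvex subgroups $A,A'$ and $r>0$. If the $r$-neighbourhoods of $gA$ and $g'A'$ meet in a set of large enough diameter, then $gAg^{-1}\cap g'A'g'^{-1}$ is infinite (see \cite{GMRS}).
\item[(H2)] An amalgam of two hyperbolic groups is hyperbolic if the edge group is quasiconvex in both and malnormal in one of them \cite{BF,KM}.
\item[(H3)] In the universal cover of a finite aspherical complex with hyperbolic fundamental group, a reduced cycle of diameter $r$ bounds in its $C(r+1)$-neighbourhood. This follows from the contraction of the Rips complex \cite[III.$\Gamma$.3]{BH}, which preserves balls about the base point.
\end{itemize}

\begin{lemma}\label{retract}
A retract $F$ of a torsion-free hyperbolic group is quasiconvex and malnormal.
\end{lemma}

\begin{proof}
Retracts are undistorted. Let $r$ be the retraction, and suppose that $w\ne1$ and $gwg^{-1}$ both lie in $F$. Then $r(g)^{-1}g$ centralizes $w$ and lies in $\ker r$. The centralizer of $w$ is infinite cyclic, and $r$ is injective on it because $r(w)=w$. Hence $g=r(g)\in F$.
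\end{proof}

\section{Groups glued from blocks}

\subsection{Construction}

\begin{definition}
A \emph{block of rank $d$} is a torsion-free hyperbolic group $A$ with elements $a_1,\dots,a_d$ which freely generate a retract of $A$.

A \emph{system of rank $d$} over a finitely generated group $\Gamma$ is a triple $\cL=(V,E,\partial)$. Here $V$ (vertices) and $E$ (edges) are free $\Gamma$-sets with finitely many orbits, and $\partial_1,\dots,\partial_d:V\to E$ are equivariant maps, called \emph{ports}, such that $\partial_1v,\dots,\partial_dv$ are distinct for each $v$. An edge may belong to any finite number of vertices. Two vertices are \emph{adjacent} if they are distinct and share an edge. We fix an equivariant \emph{position} map $p:V\sqcup E\to\Gamma$.
\end{definition}

Take a copy $A_v$ of $A$ for each $v\in V$. Let $W(\cL)$ be the free product of all the $A_v$ and the free group $F(E)$, modulo the relations which identify $a_i\in A_v$ with $\partial_iv$. Put
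$$G(\cL)=W(\cL)\rtimes\Gamma,$$
and let $\pi:G(\cL)\to\Gamma$ be the projection. The group $G(\cL)$ is generated by $\Gamma$ and by the edges and groups $A_v$ of position $1$. Besides the relations of $\Gamma$ and $A_v$, it has one relation $a_i=\gamma e\gamma^{-1}$ for each such $v$ and each $i$, where $\partial_iv=\gamma\cdot e$ and $p(e)=1$. We write $F_v=\langle\partial_1v,\dots,\partial_dv\rangle$.

\subsection{Transporting maps}

We call a map \emph{split} if it is Lipschitz and has a Lipschitz left inverse. A split map is a bilipschitz embedding. No equivariance is assumed in the next lemma.

\begin{lemma}\label{transport}
Let $\cL,\cL'$ be systems over $\Gamma,\Gamma'$, used with the same block. Let $\phi:\cL\to\cL'$ be injective on vertices and on edges and commute with the ports. Let $U:\Gamma\to\Gamma'$ be a split map such that $p\circ\phi$ is at bounded distance from $U\circ p$. Let $\phi_*:W(\cL)\to W(\cL')$ be the induced homomorphism. Then
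$$\Phi(w\gamma)=\phi_*(w)U(\gamma)$$
is a split map $G(\cL)\to G(\cL')$.
\end{lemma}

\begin{proof}
Multiplying $w\gamma$ on the right by a generator does one of two things. Either it multiplies $\gamma$ by a generator, or it multiplies $w$ by an edge or a generator of some $A_v$, of position $\gamma$. Conversely, multiplying $w$ by such an element, of position near $\gamma$, moves $w\gamma$ a bounded distance. So $\Phi$ is Lipschitz.

Define a homomorphism $r:W(\cL')\to W(\cL)$ as follows. On the edges and blocks in the image of $\phi$ it inverts $\phi_*$. It kills the other edges. On any other block $A_{v'}$ it is the retraction to $F_{v'}$, followed by the map already defined on edges. Then $r\phi_*=\mathrm{id}$. Let $U'$ be a Lipschitz left inverse of $U$. The image under $r$ of a generator of position $\gamma'$ is a bounded product of generators with positions near $U'(\gamma')$. Hence $w'\gamma'\mapsto r(w')U'(\gamma')$ is a Lipschitz left inverse of $\Phi$.
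\end{proof}

\begin{proposition}\label{hyperbolic}
If $\Gamma$ is torsion-free and hyperbolic, then so is $G(\cL)$, and the subgroups $A_v$ and $F_v$ are quasiconvex.
\end{proposition}

\begin{proof}
Lemma \ref{transport}, applied to finite systems over the trivial group, shows that each $A_v$, and the free group on any finite set of edges, embed without distortion. If $V$ is empty, then $G(\cL)$ is the free product of $\Gamma$ and a finitely generated free group. Adding the orbit of a vertex $v$ amalgamates $A_v$ along $F_v$. Now use Lemma \ref{retract}, (H2) and induction.
\end{proof}

Thus $G(\cL)$ is the fundamental group of a star of groups, with centre $F(E)\rtimes\Gamma$, leaves $A_v$ and free edge groups $F_v$. We call a group \emph{two-dimensional} if it has a finite aspherical complex of dimension at most $2$. If $\Gamma$ and $A$ are two-dimensional, so is $G(\cL)$.

\section{Transport of systems by quasi-isometric embeddings}

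In this section and the next, the block is the fundamental group of a closed hyperbolic $3$-manifold. Such blocks exist in every rank. Indeed, the reflection group of the right-angled dodecahedron maps onto $\Z/2*\Z/2*\Z/2$, so it has torsion-free subgroups of finite index which map onto any given finitely generated free group.

\begin{proposition}\label{rigid}
Let $\cL,\cL'$ be systems over two-dimensional hyperbolic groups $\Gamma,\Gamma'$. There is a constant $C_0$ with the following property. Let $f$ be a $(\lambda,c)$-embedding of $B(R)\subset G(\cL)$ into $G(\cL')$. Put $K=\lambda+c$ and suppose $R\ge C_0\lambda^2K$. Then there is a map $\phi:\{v\in V:|p(v)|\le R/2\}\to V'$ which preserves adjacency and satisfies
$$d\bigl(p(\phi(v)),\pi f(p(v))\bigr)\le C_0\lambda K.$$
\end{proposition}

\begin{proof}
The star of groups gives a finite aspherical complex for $G(\cL')$. Let $Y$ be its universal cover, and identify $G(\cL')$ with an orbit of vertices. All $3$-cells of $Y$ lie in pairwise disjoint triangulated copies of $\HH^3$, which we call \emph{sheets}. The edge spaces are quasi-isometrically embedded trees of bounded degree, and each of them separates $Y$. A sheet corresponds to a coset $gA_u$ with $p(u)=1$. We call $\pi(g)u\in V'$ its \emph{type}. Note that $\pi$ maps this coset to the position of its type.

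Fix $v$ with $|p(v)|\le R/2$. Put $o_v=p(v)$ and $S_v=A_vo_v$, and identify $S_v$ with an orbit in a triangulated $\HH^3$. Then $f$ gives a map on the hyperbolic ball of radius $\rho=R/C$ about $o_v$, with
\begin{equation}\label{qi}
d(f(x),f(x'))\le C\lambda\,d(x,x')+CK,\qquad d(x,x')\le C\lambda\,d(f(x),f(x'))+CK.
\end{equation}
By the image of a simplex we mean the image of a chosen point in it. Fibres of $f$ have diameter at most $c$ in $G(\cL)$. So at most $e^{C(r+K)}$ simplices are mapped into any ball of radius $r$. The constant $C_0$ is chosen last, so $\rho/(\lambda^2K)$ is as large as we wish. Chains have coefficients in $\Z/2$.

\medskip
\emph{Step 1. Choice of a sheet.}
Let $B_v$ be the sum of the $3$-simplices in the ball. By (H3) and induction on skeleta, there is a chain map $f_\#$ which sends each simplex to a chain within $CK$ of its image. For each vertex $y$ of $Y$ within $CK$ of $f(B_v)$, choose a vertex $\bar f(y)$ of $B_v$ whose image is within $CK$ of $y$. By \eqref{qi}, $\bar f$ extends in the same way to a chain map $\bar f_\#$ into $\HH^3$, with error $C\lambda K$. Likewise $\bar f_\#f_\#$ is chain homotopic to the inclusion, by a homotopy which moves supports by at most $C\lambda K$. As $\HH^3$ has no $4$-cells, $\bar f_\#f_\#B_v$ equals $B_v$ outside the $C\lambda K$-neighbourhood of $\partial B_v$.

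Write $f_\#B_v=\sum_P\zeta_P$, with $\zeta_P$ supported in the sheet $P$. Since sheets are disjoint, $\partial\zeta_P$ lies within $CK$ of $f(\partial B_v)$. Therefore the boundary of $\bar f_\#\zeta_P$ lies within $C\lambda K$ of $\partial B_v$, and the coefficient of $\bar f_\#\zeta_P$ is constant on the ball of radius $\rho/2$. For some sheet $P=P_v$ this constant is $1$. So every point $x$ of that ball is within $C\lambda K$ of a point whose image is within $CK$ of a cell of $\zeta_P$. In particular,
\begin{equation}\label{crude}
d(f(x),P)\le C\lambda^2K\qquad\text{if } d(x,o_v)\le\rho/2.
\end{equation}

\medskip
\emph{Step 2. A sharper bound.} We claim that
\begin{equation}\label{sharp}
d(f(x),P)\le C\lambda K\qquad\text{if } d(x,o_v)\le\rho/4.
\end{equation}
Let $r=C_1K$ with $C_1$ large, and suppose that $d(f(x),P)>C\lambda r$. An edge tree $T$ next to $P$ separates $f(x)$ from $P$. Consider the $3$-simplices in the ball of radius $\rho/4$ about $x$ whose images lie on the same side of $T$ as $f(x)$. They include all simplices within $r$ of $x$. Let $\Sigma$ be the boundary of their sum. Almost every ray from $x$ crosses $\Sigma$ an odd number of times.

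The faces of $\Sigma$ are of two kinds. An inner face lies between two simplices mapped to different sides of $T$. It is at distance at least $r$ from $x$, and its image is within $CK$ of $T$. An outer face is at distance at least $\rho/4-C$ from $x$, and by \eqref{crude} its image is within $C\lambda^2K$ of $T$. Assign to each face a vertex of $T$ nearest to its image. Faces with a common edge get vertices at distance at most $CK$.

A face at distance $s$ from $x$ projects to the visual sphere of $x$ with perimeter and area at most $Ce^{-s}$. So the faces assigned to any ball of radius $CK$ in $T$ project with total perimeter and area at most
$$\eta=e^{CK-r}+e^{C\lambda^2K-\rho/4}.$$
This is as small as we wish when $C_1$ and $C_0$ are large.

Choose a root of $T$. For a vertex $t$, let $\Sigma_t$ be the sum of the faces assigned to $t$ or to its descendants. Let $\Omega_t$ be the set of rays which cross $\Sigma_t$ an odd number of times, and $|\Omega_t|$ its normalized area. Since $\Sigma$ is a cycle, each edge of $\partial\Sigma_t$ lies on a face assigned within $CK$ of $t$. So $\Omega_t$ has perimeter at most $\eta$, and the isoperimetric inequality on the sphere gives
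\begin{equation}\label{iso}
\min\{|\Omega_t|,1-|\Omega_t|\}\le C\eta.
\end{equation}
Also $|\Omega_t|\le\eta+\sum|\Omega_{t'}|$, where $t'$ runs over the boundedly many children of $t$. If $|\Omega_{t'}|\le C\eta$ for all children, then $|\Omega_t|<1/2$, and \eqref{iso} gives $|\Omega_t|\le C\eta$ with the same constant. Only finitely many $\Sigma_t$ are non-zero, so by induction the bound holds at the root. But there $|\Omega_t|=1$. This contradiction proves \eqref{sharp}.

\medskip
\emph{Step 3. Adjacent vertices $v,w$ have different sheets.}
Suppose $P_v=P_w=P$, and let $\zeta_P$ be the chain constructed for $v$. Choose $x'\in S_v$ within $C\lambda K$ of $o_v$, with $f(x')$ within $CK$ of a cell of $\zeta_P$. Let $x\in S_w$ be any point within $\rho/C_2$ of $o_w$, where $C_2$ is a large constant. The points $o_v,o_w$ are at bounded distance. Join $x'$ to $o_v$ in $S_v$, and $o_w$ to $x$ in $S_w$.

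This chain of points stays $\rho/C$ away from $\partial B_v$. So its image stays $\rho/(C\lambda)$ away from $\partial\zeta_P$. By \eqref{sharp}, the image is within $C\lambda K$ of a path in $P$ which starts in a cell of $\zeta_P$. That path stays far from $\partial\zeta_P$, so it also ends in a cell of $\zeta_P$. Hence $f(x)$ is within $C\lambda K$ of $f(B_v)$, and $d(x,S_v)\le C\lambda^2K$.

By quasiconvexity, the ball of radius $\rho/(2C_2)$ in $S_w$ then lies in a fixed neighbourhood of $S_v$. But no neighbourhood of $S_v$ contains all of $S_w$, because $F_w$ has infinite index in $A_w$. There are finitely many orbits of adjacent pairs, so this is a contradiction for large $C_0$.

\medskip
\emph{Step 4. Their types are adjacent.}
Let $e$ be a common edge of $v$ and $w$. The points $e^no_v\in S_v$ and $e^no_w\in S_w$ are at bounded distance. For $|n|\le\rho/C$, their images are within $C\lambda K$ of both $P_v$ and $P_w$, and they form a set of diameter at least $\rho/(C\lambda)$. By quasiconvexity, fixed neighbourhoods of $P_v$ and $P_w$ share a long geodesic. By (H1), some $g\neq1$ stabilizes both sheets.

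In the Bass--Serre tree, $g$ cannot fix two edges at a sheet, by malnormality. So $P_v$ and $P_w$ are neighbours of one central vertex, which we translate to the base vertex. Let $v',w'$ be their types. Then $g$ lies in conjugates, inside $F(E)$, of the free factors $F_{v'}$ and $F_{w'}$. This forces $v'$ and $w'$ to share an edge. If $v'=w'$, then malnormality of a free factor gives $P_v=P_w$, contrary to Step 3.

Let $\phi(v)$ be the type of $P_v$. The required estimate is the image of \eqref{sharp} under $\pi$.
\end{proof}

\section{Local rules}

\begin{definition}
A \emph{rule} for a pair of groups $\Gamma,\Gamma'$ consists of a finite set $\cS\subset\Gamma\setminus\{1\}$, a finite alphabet $\cA$, sets $\cR_s\subset\cA^2$ and elements $s_\alpha\in\Gamma'\setminus\{1\}$, for $s\in\cS$ and $\alpha\in\cA$. A \emph{solution} on $B\subset\Gamma$ is a map $(\alpha,U):B\to\cA\times\Gamma'$ such that
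$$(\alpha(g),\alpha(gs))\in\cR_s,\qquad U(gs)=U(g)s_{\alpha(g)}$$
whenever $s\in\cS$ and $g,gs\in B$.
\end{definition}

\begin{proposition}\label{encode}
Given two rules for two-dimensional hyperbolic groups $\Gamma,\Gamma'$, there are systems $\cL=\cL_1\sqcup\cL_2$ over $\Gamma$ and $\cL'=\cL'_1\sqcup\cL'_2$ over $\Gamma'$ with the following properties.
\begin{itemize}
\item[(a)] A solution of the $i$-th rule on $\Gamma$, with $U$ split, gives a split map $G(\cL_i)\to G(\cL_i')$ of the form $w\gamma\mapsto\phi_*(w)U(\gamma)$.
\item[(b)] A map $f$ as in Proposition \ref{rigid} gives solutions $(\alpha_i,U_i)$ of both rules on $B(R/3)\subset\Gamma$, with $d(U_1(g),U_2(g))\le C\lambda K$ for all $g$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1. Systems for one rule.} The source system has vertices $\Gamma$, edges $\Gamma\times\cS$, and ports
$$\partial^-_sg=(g,s),\qquad\partial_s^+g=(gs,s).$$
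A vertex of the target system is a tuple $v'=(g',\alpha,(\beta_s)_{s\in\cS})$ with $g'\in\Gamma'$ and $(\alpha,\beta_s)\in\cR_s$ for all $s$. The edge set is $\Gamma'\times\cS\times\cA$, and
$$\partial_s^-v'=(g',s,\alpha),\qquad\partial_s^+v'=(g's_\alpha,s,\beta_s).$$
Positions are first coordinates. If a map $\phi$ on vertices satisfies
\begin{equation}\label{ports}
\partial_s^+\phi(g)=\partial_s^-\phi(gs),
\end{equation}
then its first two coordinates form a solution. Conversely, a solution with $U$ injective gives an injective map of systems:
$$g\mapsto(U(g),\alpha(g),(\alpha(gs))_s),\qquad(g,s)\mapsto(U(g),s,\alpha(g)).$$

Take the disjoint union of the systems for the two rules, with disjoint sets of ports. Give each vertex a new private edge at each port of the other rule. Then \eqref{ports} can only hold if both vertices belong to the rule which owns the port. Let $d$ be the number of ports.

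\emph{Step 2. Making the ports visible.} Let $m\ge2$ bound the number of target vertices on an edge. Choose a finite connected graph $J$ such that
\begin{itemize}
\item the identity is the only endomorphism of $J$;
\item every edge of $J$ lies in a clique with $m+1$ vertices;
\item $J$ has $d$ distinct, pairwise non-adjacent vertices $u_1,\dots,u_d$.
\end{itemize}
A large random graph has these properties with probability close to $1$. For the first, see \cite[Chapter 4]{HN}. The others are elementary.

In the source and in the target, replace each vertex $v$ by the vertices $(v,u)$, $u\in J$, all at position $p(v)$, and join them by a new copy of the edges of $J$. Attach the old edge $\partial_iv$ to $(v,u_i)$. Add private edges so that all vertices have the same rank, and number the ports of $(v,u)$ in a way which depends only on $u$. These are the systems $\cL,\cL'$. Injective maps of the old systems lift to them, so (a) follows from Lemma \ref{transport}.

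For (b), let $\tilde\phi$ be the map given by Proposition \ref{rigid}. Since the $u_i$ are non-adjacent in $J$, a clique containing two vertices on an old edge consists only of vertices on that edge. So it has at most $m$ elements. It follows that $\tilde\phi$ maps each copy of $J$ into a single copy of $J$. Hence $\tilde\phi(v,u)=(\phi(v),u)$ for some map $\phi$. If $\partial_iv=\partial_jw$ with $i\ne j$, then $(\phi(v),u_i)$ and $(\phi(w),u_j)$ are adjacent, which means that $\partial_i\phi(v)=\partial_j\phi(w)$. This is \eqref{ports}. Both $U_1$ and $U_2$ are within $C_0\lambda K$ of $\pi f$.
\end{proof}

\section{A rule which forces a drift}\label{drift}

From now on $\Delta$ is a fixed admissible function.

\subsection{Tiles}

Let $\cT$ be a finite set of Wang tiles, with a subset $\cT_0$ and a map $\nu:\cT\to\{1,2,3\}$. A tiling $\theta$ of $\N^2$ or of a square $[0,m]^2$ is \emph{seeded} if $\theta(0,0)\in\cT_0$. Its \emph{drift} is
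$$\sigma(n)=\sum_{0\le i<n}\bigl(\nu(\theta(i,0))-2\bigr).$$

\begin{lemma}\label{tiles}
One can choose $(\cT,\cT_0,\nu)$ so that
\begin{itemize}
\item[(a)] some seeded tiling of $\N^2$ has $|\sigma(n)|\le\Delta(n)$ for all $n\ge1$;
\item[(b)] every seeded tiling of $[0,2^{CR}]^2$ has $\sigma(n)\ge\Delta(R)$ for some $n\le6R$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a machine whose input is an infinite word $\nu_0\nu_1\cdots$ in the letters $1,2,3$. It checks that $\nu_0=\nu_1=2$. At stage $j=0,1,\dots$ it checks that the letters with indices in $[2^{j+1},2^{j+2})$ are, for some $k\le 2^j$, first $k$ threes, then $k$ ones, and then twos. It then runs the machine of Definition \ref{admissible} on $(2^j,k)$. It halts if a check fails or that run rejects. Stage $j$ is over by time $2^{C2^j}$.

Take the usual tiles of this machine \cite{Ro}. Rows are successive configurations, and horizontal colours record the side on which the head lies. A tile of $\cT_0$ in the corner forces the bottom row to be an initial configuration, with arbitrary input. There are no tiles for halting. Let $\nu$ read the input letter. For (a), take $k=\Delta(2^j)$ and an accepting run at each stage. For (b), use the stage with $R\le2^j<2R$, and $n=2^{j+1}+k$.
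\end{proof}

\subsection{Embeddings with variable speed}

Let
$$Q=\langle x,\xi\mid\xi x\xi^{-1}=x^2\rangle\times\langle y,\eta\mid\eta y\eta^{-1}=y^2\rangle.$$
The Rips construction \cite{Ri} gives a torsion-free $C'(1/6)$ group $A^0$, hence a two-dimensional hyperbolic group, which maps onto $Q\times F(b_1,b_2)$ with finitely generated kernel. The induced map $q:A^0\to Q$ also has finitely generated kernel $N$. Choose lifts $a_i$ of $(x,b_i)$. They make $A^0$ a block of rank $2$.

Consider two systems over $\Z=\langle z\rangle$, both with edges $e_n$, $n\in\Z$. The first has vertices $v_n$ with ports $(e_n,e_{n+1})$. The second has vertices $v_n^\nu$, $\nu=1,2,3$, with ports $(e_n,e_{n+\nu})$. The position is $z^n$ in all cases. With the block $A^0$ they define two-dimensional hyperbolic groups $\Lambda$ and $\Lambda'$. Explicitly,
$$\Lambda=\langle A^0,z\mid za_1z^{-1}=a_2\rangle.$$
Extend $q$ to $\Lambda$ by $q(z)=x$. For $a\in A^0$, let $a^{(\nu)}\in\Lambda'$ be its copy in the block of $v_0^\nu$. Put
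$$\Gamma=\Lambda*\langle t\rangle,\qquad\Gamma'=\Lambda'*\langle t\rangle.$$
On each of these groups, $h$ denotes the exponent sum of $z$.

Let $(\nu_n)_{n\in\Z}$ be any sequence in $\{1,2,3\}$, and define $m_0=0$, $m_{n+1}-m_n=\nu_n$. Apply Lemma \ref{transport} to $e_n\mapsto e_{m_n}$, $v_n\mapsto v^{\nu_n}_{m_n}$. We get a split map $U:\Lambda\to\Lambda'$ with $U(1)=1$ and
\begin{equation}\label{speed}
U(ga)=U(g)a^{(\nu)},\qquad U(gz)=U(g)z^{\nu},\qquad\text{where }a\in A^0,\ \nu=\nu_{h(g)}.
\end{equation}

\subsection{The rule}

A letter consists of a symbol $\tau\in\cT\cup\{\square\}$, a speed $\nu\in\{1,2,3\}$, and possibly a flag. In a flagged letter we require $\tau\in\cT$ and $\nu=\nu(\tau)$. A \emph{seed} is a flagged letter with $\tau\in\cT_0$. Let $n_1,\dots,n_l$ be non-trivial generators of $N$, and let $\tilde y\in A^0$ be a lift of $y$. The elements $s\in\cS$, and the conditions on the letters at $g$ and $gs$, are as follows.
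\begin{itemize}
\item $s=n_i$ or $s=a_1^{-1}z$: the two symbols are equal.
\item $s=a_1$: if the first symbol is a tile, then the second is a tile which fits to its right.
\item $s=\tilde y$: if the first symbol is a tile, then the second is a tile which fits above it.
\item $s=z$: if the first letter is flagged, then so is the second.
\item $s=t$: at least one of the two letters is a seed.
\end{itemize}
For a letter $\alpha$ of speed $\nu$, we obtain $s_\alpha$ from $s$ by substituting $a^{(\nu)}$ for $a\in A^0$, $z^\nu$ for $z$, and $t$ for $t$.

\begin{lemma}\label{good}
The rule has a solution on $\Gamma$ with $U$ split, $U(1)=1$, and
$$|h(U(gz^n))-h(U(g))-2n|\le2\Delta(CR)\qquad\text{whenever }g,gz^n\in B(R).$$
\end{lemma}

\begin{proof}
Take the tiling $\theta$ of Lemma \ref{tiles}(a). Put $\nu_n=\nu(\theta(n,0))$ for $n\ge0$. For $n<0$ put $\nu_n=2$ and $\sigma(n)=0$. Give $g\in\Lambda$ the symbol $\theta(i,j)$ if $q(g)=x^iy^j$ with $i,j\ge0$, and $\square$ otherwise. Give it the speed $\nu_{h(g)}$. Flag the elements $z^n$, $n\ge0$. Together with \eqref{speed}, this is a solution on $\Lambda$ with a seed at $1$.

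For a reduced word $g=g_0t^{\epsilon_1}g_1\cdots t^{\epsilon_k}g_k$ in $\Gamma$, with $g_i\in\Lambda$ and $\epsilon_i=\pm1$, put
$$\alpha(g)=\alpha(g_k),\qquad U(g)=U(g_0)t^{\epsilon_1}U(g_1)\cdots t^{\epsilon_k}U(g_k).$$
The longer of $g$ and $gt$ has $g_k=1$, so it is a seed. A Lipschitz left inverse of $U$ is defined by the same formula. The quantity to be estimated equals $|\sigma(h(g_k)+n)-\sigma(h(g_k))|$, and both arguments have absolute value at most $CR$.
\end{proof}

\begin{lemma}\label{forced}
For every solution on $B(CR)$ there are $g\in\{1,t\}$ and $0\le n\le6R$ with
$$h(U(gz^n))-h(U(g))-2n\ge\Delta(R).$$
\end{lemma}

\begin{proof}
One of $1,t$ is a seed. After a translation we may assume that it is $1$.

We first claim that, for $v\in A^0$, the points $v$ and $n_i^{\pm1}v$ are joined by right multiplications by generators of $N$ inside a ball of radius $C(|v|+1)$. This is clear for $v=1$. Write $v=sv'$ with $s$ a generator and $|v'|<|v|$. Then $n_i^{\pm1}v=sm_1\cdots m_kv'$, where the $m_j$ are generators of $N$ or their inverses and $k$ is bounded. The points $sm_1\cdots m_{j-1}v'$ and $sm_1\cdots m_jv'$ are joined by a left translate, by a bounded element, of a path for $v'$. So the radius grows by a constant with each letter, which proves the claim.

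A \emph{move} on a word in the generators of $A^0$ replaces a subword by another with the same image in $Q$, both of bounded length. The claim and the first condition of the rule give the following. If $w,w'$ are related by moves through words of length at most $L$, then $uw$ and $uw'$ carry the same symbol, provided that the solution is defined on $B(|u|+CL)$.

Define words $X_0=\emptyset$ and $X_{2i+\epsilon}=\xi X_i\xi^{-1}x^\epsilon$, for $\epsilon\in\{0,1\}$ and $2i+\epsilon\ge1$. The word $X_i$ represents $x^i$. Using $\xi^{-1}x^2=x\xi^{-1}$ to carry binary digits, we pass from $X_ix$ to $X_{i+1}$ by moves through words of length at most $C\log(i+2)$. Define $Y_j$ in the same way from $y,\eta$. Lift these words to $A^0$ letter by letter, with $x\mapsto a_1$ and $y\mapsto\tilde y$. Let $\theta(i,j)$ be the symbol at $X_iY_j$.

The two factors of $Q$ commute. So $X_iY_ja_1$ is related to $X_{i+1}Y_j$, and $X_iY_j\tilde y$ to $X_iY_{j+1}$, through words of length at most $C\log(i+j+2)$. Hence, if the constant in the statement is large enough, $\theta$ is a seeded tiling of the square in Lemma \ref{tiles}(b).

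Finally, let $m\ge1$, $k\ge 0$ and $m+k\le6R$. The element $z^ma_1^k=z^{m-1}a_2^kz$ has the same symbol as $z^{m-1}a_2^ka_1$, by the condition for $a_1^{-1}z$. By moves, this is also the symbol of $z^{m-1}a_1^{k+1}$. So for $n\le6R$, the symbols at $z^n$, $a_1^n$ and $X_n$ agree. As $z^n$ is flagged, its speed is $\nu(\theta(n,0))$. Therefore $U(z^n)=U(1)z^{2n+\sigma(n)}$, and Lemma \ref{tiles}(b) applies.
\end{proof}

\section{Lower and upper bounds on distortion}

\subsection{Statement of the theorem}

\begin{theorem}\label{precise}
Let $\Delta$ be admissible. There are torsion-free hyperbolic groups $G,G'$ of cohomological dimension $3$ and a constant $C$ such that the following holds.
\begin{itemize}
\item[(i)] If $B(CR)\subset G$ has a $(\lambda,c)$-embedding into $G'$, then
$$\lambda^2(\lambda+c)>R\qquad\text{or}\qquad C\lambda(\lambda+c)\ge\Delta(R).$$
\item[(ii)] There is a map $G\to G'$ which is a $(C,C\Delta(CR))$-embedding on every ball $B(R)$.
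\item[(iii)] Every ball $B(R)$ has a $(C\sqrt{\Delta(CR)},0)$-embedding into $G'$.
\end{itemize}
Presentations of $G$ and $G'$ can be computed from a machine for $\Delta$.
\end{theorem}

Apply Proposition \ref{encode} to two rules. The first is the rule of Section \ref{drift}. The second has one letter, $\cS=\{z\}$ and $z_\alpha=z^2$. Put
$$G=G(\cL),\qquad G^\circ=G(\cL'),\qquad G'=G^\circ*F_2,$$
where $F_2$ is free of rank $2$. The presentations show that $G'$ is the target group obtained from the same rules when $\Gamma'$ is replaced by $\Gamma'*F_2$. The groups are hyperbolic by Proposition \ref{hyperbolic}. They have $3$-dimensional classifying spaces and contain closed $3$-manifold groups. Every step is effective; the graph $J$ and the $3$-manifold block are found by search.

\subsection{Proof of Theorem \ref{precise} -- Part (i)}

Suppose $\lambda^2K\le R$, where $K=\lambda+c$. Proposition \ref{encode}(b) gives solutions $U_1,U_2$ of the two rules, at distance at most $C\lambda K$ from each other. Extend $h$ by zero on $F_2$. The second rule says that $h(U_2(gz^n))-h(U_2(g))=2n$. Comparing this with Lemma \ref{forced} for $U_1$, we get $\Delta(R)\le C\lambda K$.

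\subsection{Proof of Theorem \ref{precise} -- Part (ii)}

Put $G_1=G(\cL_1)$ and $G_1'=G(\cL_1')$. Let $\Phi:G_1\to G_1'$ be the split map given by Lemma \ref{good} and Proposition \ref{encode}(a). The part of $\cL_2$ with positions in $\langle z\rangle$ is a system over $\langle z\rangle$; let $H$ be its group. The presentations give
$$G=G_1*_{\langle z\rangle}H,\qquad G^\circ=G_1'*_{\langle z^2\rangle}\iota(H),$$
where $\iota$ is an injective homomorphism with $\iota(z)=z^2$. By Lemma \ref{transport}, all four vertex groups are undistorted. (For $H$ and $\iota(H)$, the required left inverses come from $h$.) The subgroup $\langle z\rangle$ is a retract of $G$. By Lemma \ref{retract} and (H1), two distinct cosets of it stay close only for a bounded time, and each has a bounded projection on the other.

We replace $G$ by the graph $X$ with vertex set $G\times\{1,2\}$. Its first layer has the edges given by generators of $G_1$, its second layer has those given by generators of $H$, and a \emph{rung} joins $(g,1)$ to $(g,2)$. The map $g\mapsto(g,1)$ is bilipschitz and coarsely onto, so it suffices to embed balls of $X$ about the root $(1,1)$. Components of the layers are called \emph{pieces}. The rungs over a coset $g\langle z\rangle$ form a \emph{line}. Pieces and lines are the vertices and edges of the Bass--Serre tree, which we root at $G_1$.

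On each line $\ell$ choose a base point $b_\ell$ nearest to the root. Suppose that $\ell^-$ is the line preceding $\ell$ in the tree. A geodesic from the root to $b_\ell$ crosses $\ell^-$, so $\ell^-$ projects to $\ell$ near $b_\ell$. Hence
\begin{equation}\label{gate}
|n|\le C\,d(\ell^-,b_\ell z^n)+C.
\end{equation}

We define $f_0:X\to G^\circ$ piece by piece, starting with $\Phi$ on the root piece. Suppose that a new piece is entered through $\ell$. Put $b=b_\ell$, and let $b'$ be the image of $b$ in the preceding piece. According to the layer of the new piece, put
$$f_0(bg,1)=b'\Phi(g)\qquad\text{or}\qquad f_0(bg,2)=b'\iota(g).$$
Then $f_0$ is uniformly bilipschitz on each piece. On the two sides of $\ell$ we have
$$f_0(bz^n,2)=b'z^{2n},\qquad f_0(bz^n,1)=b'z^{2n+j_\ell(n)}.$$
We call $j_\ell(n)$ the \emph{jump} of the rung. As speeds lie in $\{1,2,3\}$, the function $j_\ell$ is $1$-Lipschitz, and $j_\ell(0)=0$. If the rung lies in $B(R)$, so do the base points of $\ell$ and of the lines before it, up to a bounded error. So Lemma \ref{good} gives
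\begin{equation}\label{jump}
|j_\ell(n)|\le2\Delta(CR)\qquad\text{for rungs in }B(R).
\end{equation}

Sending $\ell$ to $\ell'=b'\langle z^2\rangle$ defines a map of Bass--Serre trees. Distinct lines of a piece are at infinite Hausdorff distance, so their images are distinct. The map of trees is therefore locally injective, and hence injective.

\begin{lemma}\label{additive}
Let $x,y\in X$, and fix a geodesic between them.
\begin{itemize}
\item[(a)] Let $M$ bound the absolute values of the jumps of those rungs of the geodesic which belong to lines separating $x$ from $y$. Then $d(f_0(x),f_0(y))\le C\,d(x,y)+CM$.
\item[(b)] If $x,y\in B(R)$, then $d(x,y)\le C\,d(f_0(x),f_0(y))+C\Delta(CR)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_m$ be the lines separating $x$ from $y$, in order. At most two of them touch the piece on this path which is closest to the root. Call these the \emph{top} lines. For every other line, the preceding line is its neighbour in the list.

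(a) Cut the geodesic where it first crosses each $\ell_i$. Consecutive cuts have endpoints in a common piece, so the stretches between them contribute at most $C\,d(x,y)$. At a line which is not a top line, the jump is at most $|n|$. By \eqref{gate}, this is at most $C$ plus $C$ times the length of a neighbouring stretch. Since $m\le d(x,y)$, these jumps contribute at most $C\,d(x,y)$. The top lines contribute at most $CM$.

(b) Put $d'=d(f_0(x),f_0(y))$. By (a) and \eqref{jump}, $d'\le CR$. A geodesic from $f_0(x)$ to $f_0(y)$ meets the disjoint cosets $\ell_1',\dots,\ell_m'$ in order, so $m\le d'+1$. It meets $\ell_i'$ at a point $f_0(bz^n,2)$. This point is also at bounded distance from some $f_0(bz^{n'},1)$. The numbers $|n|+1$ and $|n'|+1$ are comparable, and $|n-n'|\le|j_{\ell_i}(n')|+C$.

These points of $X$ form a chain from $x$ to $y$. Its steps inside pieces have total length at most $C(d'+1)$. By \eqref{gate}, the same holds for its steps across lines other than the top ones. In particular the chain reaches each top line within $CR$ of $x$ or $y$. So $|n|,|n'|\le CR$ there, and by \eqref{jump} the step across that line has length at most $C\Delta(CR)$.
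\end{proof}

Lemma \ref{additive} and \eqref{jump} prove (ii).

\subsection{Proof of Theorem \ref{precise} -- Part (iii)}

We spread each large jump over a collar, and then use the free factor $F_2$ to separate points again. Fix $R$ and put $k=\lceil\sqrt{\Delta(CR)}\rceil$. We take $C$ so large that all rungs in $B(2R+2k+2)$ have jumps of absolute value at most $2k^2$. We work on $B(2R)$, which contains the geodesics between points of $B(R)$.

Call the rung over $b_\ell z^n$ \emph{far} if $|n|\ge C_3k$. For large $C_3$, far rungs of different lines are more than $8k$ apart. Indeed, a geodesic from the root to a far rung of $\ell$ follows $\ell$ for its last $C_3k/C$ steps. If two such rungs were within $8k$, then the two geodesics, and so the two lines, would stay close for too long.

For $x$ on the side of $\ell$ which contains its $H$-piece, let $r(x)$ be the distance from $x$ to $\{(bz^n,2):|n|\ge C_3k\}$. Let $n(x)$ be an index where this distance is attained. The \emph{collar} of $\ell$ consists of those $x$ with $r(x)\le k$. Different collars are disjoint and are not joined by edges. Put $f_1=f_0$ outside the collars. On the collar of $\ell$ put
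$$f_1(x)=b'z^{\,2n(x)+\lfloor(1-r(x)/k)\,j_\ell(n(x))\rfloor}.$$
No far rung of another line is near this collar. So Lemma \ref{additive}(a) gives
\begin{equation}\label{collar}
d(f_0(x),b'z^{2n(x)})\le Ck\qquad\text{if } r(x)\le k+1.
\end{equation}
In particular $d(f_0,f_1)\le Ck^2$.

We check that the ends of every edge $xx'$ have images at distance at most $Ck$.
\begin{itemize}
\item If neither end is in a collar, then the edge lies in a piece, or it is a rung with jump at most $C_3k$.
\item If both ends are in a collar, then $|n(x)-n(x')|\le Ck$ and $|r(x)-r(x')|\le1$. So the exponents differ by at most $Ck+2k^2/k$.
\item If only $x$ is in the collar of $\ell$ and the edge is not a rung of $\ell$, then $r(x)=k$, and we apply \eqref{collar} to $x'$.
\item If $x$ is in the collar of $\ell$ and the edge is a rung of $\ell$, there are two cases. For a far rung the two images coincide. Otherwise both lie within $Ck$ of $b'$.
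\end{itemize}
With Lemma \ref{additive}(b), we obtain for $x,y\in B(R)$
\begin{equation}\label{weak}
d(f_1(x),f_1(y))\le Ck\,d(x,y),\qquad d(x,y)\le C\,d(f_1(x),f_1(y))+Ck^2.
\end{equation}

A point of $G^\circ$ lies in one coset of each vertex group, so it has at most two preimages under $f_0$. It lies in $b'\langle z\rangle$ for at most two lines $\ell$, and on the collar of such a line it determines $n(x)$ up to $Ck^2$. Hence the fibres of $f_1$ have at most $2^{Ck}$ points.

Assign to each $x$ a positive word of length exactly $Ck$ in $F_2$, injectively on each fibre. Append $k$ copies of a fixed generator, and call the result $w(x)$. Put $f(x)=f_1(x)w(x)\in G^\circ*F_2$. For $x\ne y$,
$$d(f_1(x),f_1(y))+2k\le d(f(x),f(y))\le d(f_1(x),f_1(y))+Ck.$$
By \eqref{weak}, $f$ is a $(Ck,0)$-embedding. This completes the proof of Theorem \ref{precise}.

\subsection{Proof of Theorems \ref{mainD} and \ref{mainc}}

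The conditions are necessary by Proposition \ref{necessary}. Conversely, let $\psi$ be admissible.

For Theorem \ref{mainc} take $\Delta=\psi$. Part (ii) gives $c_\lambda\preceq\psi$ for $\lambda\ge C$. Since $\psi(R)\le R$, part (i) gives $\psi\preceq c_\lambda$ for each fixed $\lambda$.

For Theorem \ref{mainD} take $\Delta(R)=\min\{R,\psi(R)^2\}$, which is admissible. Part (iii) gives $D\preceq\psi$. Part (i) gives $C\,D(CR)\ge\min\{R^{1/3},\psi(R)\}$, so $\psi\preceq D$.

\section{Examples}\label{examples}

\subsection{Powers and logarithms}

Admissibility allows time exponential in $R$, so the usual functions satisfy it after rounding. Theorem \ref{mainD} gives pairs of hyperbolic groups with $D$ equivalent to
$$R^\alpha,\qquad R^{1/\pi},\qquad e^{\sqrt{\log R}},\qquad(\log R)^\beta,\qquad\log\log R,$$
for any algebraic numbers $0<\alpha\le1/3$ and $\beta>0$. Theorem \ref{mainc} gives in addition $c_\lambda\simeq R^\alpha$ for all algebraic $0<\alpha\le1$, and $c_\lambda\simeq R/\log R$.

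The map in Theorem \ref{precise}(ii) does not depend on $R$. Taking $\Delta\simeq\log R$, we get an analogue for groups of the unipotent example of \cite{Sh}.

\begin{corollary}
There are hyperbolic groups $G,G'$ and a map $G\to G'$ which is a $(C,C\log R)$-embedding on every ball $B(R)$, $R\ge2$, although $G$ does not embed quasi-isometrically in $G'$. The error $\log R$ cannot be replaced by $o(\log R)$, whatever the multiplicative constant.
\end{corollary}

\subsection{Slow growth}

\begin{corollary}
For every computable, non-decreasing, unbounded function $\psi$ with positive integer values, there is a pair of hyperbolic groups such that $D$ is unbounded and $D\preceq\psi$.
\end{corollary}

\begin{proof}
Let $\psi_0(R)$ be the largest of $1$ and those values $\psi(j)\le R^{1/3}$, $j\le R$, whose computation takes at most $R$ steps. This function is admissible, unbounded and at most $\psi$. Apply Theorem \ref{mainD}.
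\end{proof}

\subsection{Deciding whether the distortion is bounded}

\begin{corollary}
The problem of deciding, from presentations of two hyperbolic groups, whether the first embeds quasi-isometrically in the second is $\Sigma^0_2$-complete.
\end{corollary}

\begin{proof}
By compactness, an embedding exists if and only if there is $k$ such that every ball has a $(k,k)$-embedding. This is a $\Sigma_2^0$ condition. Conversely, given a program which enumerates a set, let $e(R)$ be the number of distinct elements it lists within $R$ steps. The function $\Delta(R)=\min\{R,1+e(R)\}$ is admissible. By Theorem \ref{precise}, $G$ embeds in $G'$ if and only if the set is finite. Finiteness of an enumerable set is a $\Sigma^0_2$-complete problem.
\end{proof}

Our upper bound holds up to $\sqrt R$, but Proposition \ref{rigid} needs $\lambda^2(\lambda+c)\lesssim R$. Our maps are also far from being surjective. This leaves two questions.

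\begin{question}
Does Theorem \ref{mainD} hold up to $\sqrt R$? Can the distortion growth between two hyperbolic groups lie strictly between $\sqrt R$ and $R$?
\end{question}

\begin{question}
Which growth rates occur if one asks for approximate equivalences of balls in place of embeddings?
\end{question}

\end{document}
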